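\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bm}{\mathbf{m}}
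\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title[Kronecker points on expanding horocycles]{Kronecker points on expanding horocycles and the pair correlation of $n^2\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the points $\alpha,2\alpha,\dots,N\alpha$, placed on the closed horocycle of length $N^\kappa$, equidistribute in $\SL_2(\R)/\SL_2(\Z)$ along a set of $N$ of logarithmic density one. This holds for every $\kappa>1$, under a Diophantine condition whose exponent is best possible. For rational $\alpha$ it gives equidistribution of very sparse sets of rational points. The case $\kappa=2$ proves the Rudnick--Sarnak conjecture on the pair correlation of $n^2\alpha$ along a set of logarithmic density one, in particular for every real algebraic irrational $\alpha$.
\end{abstract}

\maketitle

\section{Main results}

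\subsection{The main theorem}
Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$. We view $X=G/\Gamma$ as the space of unimodular lattices in $\R^2$, with base point $x_0=\Z^2$ and invariant probability measure $\bm_X$. Put
\[
u(r)=\begin{pmatrix}1&0\\ r&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y^{-1/2}&0\\0&y^{1/2}\end{pmatrix},\qquad U=u(\R).
\]
The curve $a(y)Ux_0$ is the closed horocycle of length $y$. Einsiedler, Mozes, Shah and Shapira \cite{EMSS} study the primitive rational points of a given denominator on these curves and on their higher dimensional analogues. Their sets are large, and in higher dimension they are invariant under a group generated by unipotents. We consider sets that have no such symmetry and whose size may be an arbitrarily small power of the length.

Fix $\kappa>1$. For $\alpha\in\R$ and $N\in\N$ define a measure on $\R_{>0}\times X$ by
\[
\bm_{N,\alpha}=\frac1N\sum_{n\ge1}\delta_{\left(n/N,\ a(N^\kappa)u(n\alpha)x_0\right)} .
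\]
We write $\|\cdot\|$ for the distance to the nearest integer.

\begin{theorem}\label{main}
Let $\kappa>1$, $0<\nu<1+2/\kappa$ and $c>0$. Let $N_i'<N_i$ be positive integers with $N_i/N_i'\to\infty$, and let $\alpha_i$ be real numbers such that
\begin{equation}\label{dioph}
\|r\alpha_i\|\ge c\,r^{-\nu}\qquad\text{for all integers }1\le r\le N_i^{\kappa/2+c}.
\end{equation}
Then for every $\Phi\in C_c(\R_{>0}\times X)$,
\[
\frac1{\log(N_i/N_i')}\sum_{N_i'<N\le N_i}\frac1N
\left|\int\Phi\,d\bm_{N,\alpha_i}-\iint\Phi\,dt\,d\bm_X\right|\longrightarrow0 .
\]
\end{theorem}

Taking $N_i'=1$ and running a diagonal argument over a countable family of test functions, we obtain the following.

\begin{corollary}\label{density}
Let $\kappa>1$, and suppose that $\inf_{r\ge1}r^\nu\|r\alpha\|>0$ for some $\nu<1+2/\kappa$. Then there is a set $\cN\subset\N$ of logarithmic density one along which $\bm_{N,\alpha}\to dt\times\bm_X$ in the weak$^*$ topology.
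\end{corollary}

Theorem~\ref{main} allows $\alpha_i=b_i/k_i$. The points then form a short arithmetic progression of rational points of denominator $k_i$. The length of the horocycle may be any power $k_i^{\varrho}$ with $0<\varrho<2$. This is the intermediate range singled out in the last remark of \cite[\S2]{EMSS}.

\begin{remark}
The exponent $1+2/\kappa$ cannot be raised. Suppose that $\|r\alpha\|\le r^{-\nu'}$ for infinitely many $r$, where $\nu'>1+2/\kappa$, and fix $2/\kappa<a_1<a_2<\nu'/(1+\kappa/2)$. The lattice $a(N^\kappa)u(n\alpha)\Z^2$ has a nonzero vector with coordinates bounded by $rN^{-\kappa/2}$ and $nN^{\kappa/2}r^{-\nu'}$. Hence all the mass escapes along the ranges $r^{a_1}\le N\le r^{a_2}$.
\end{remark}

\subsection{An application}
The pair correlation function of the sequence $n^2\alpha$ modulo one is
\[
R_N(s,\alpha)=\frac1N\,\#\left\{1\le j\ne l\le N:\ \|j^2\alpha-l^2\alpha\|\le \frac sN\right\}.
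\]
Rudnick and Sarnak \cite{RS} proved that $R_N(s,\alpha)\to2s$, the Poisson value, for Lebesgue almost every $\alpha$. The same is conjectured for every $\alpha$ that is not too well approximable by rationals \cite{RS,RSZ,HB}.

\begin{theorem}\label{pair}
Suppose that $\inf_{r\ge1}r^\nu\|r\alpha\|>0$ for some $\nu<2$. Then there is a set $\cN\subset\N$ of logarithmic density one such that
\[
\lim_{N\to\infty,\ N\in\cN}R_N(s,\alpha)=2s\qquad\text{for every }s>0 .
\]
\end{theorem}

By Roth's theorem this applies to every real algebraic irrational. The full conjecture asserts convergence along all $N$. We do not prove this, and our argument gives no rate.

\subsection{Earlier work}
For the full set of primitive rational points much more is now known than in \cite{EMSS}, including power savings \cite{EBLS}, joinings \cite{ELS}, and limit laws along the whole trajectory \cite{FD}.

The measures $\bm_{N,\alpha}$ were studied by Marklof and Str\"ombergsson \cite{MS}, who also found the link between $\kappa=2$ and the pair correlation. They prove equidistribution for every $\kappa$ and almost every $\alpha$. For a given Diophantine $\alpha$, their spectral method gives convergence along all $N$ when $\kappa<1$. Bounds for Fourier coefficients extend this range, but even the conjectured bounds give only $\kappa<2$. The value $\kappa=2$ is the square root barrier, where the number of points is the square root of the length.

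For the pair correlation, Heath-Brown \cite{HB} obtained an estimate for Diophantine $\alpha$ that becomes an asymptotic formula as $s\to\infty$. Truelsen \cite{Tr} related the conjecture to divisor problems in arithmetic progressions. Rudnick, Sarnak and Zaharescu \cite{RSZ} treated certain well approximable $\alpha$ along subsequences. As far as we know, for $\alpha=\sqrt2$ neither the Poisson limit nor equidistribution with any $\kappa\ge2$ was known along any subsequence.

\section{Outline and initial steps}

Throughout, $\beta=\kappa+1>2$. The letter $p$ denotes a prime and $\tau$ is the divisor function. Implied constants may depend on $\kappa,\nu,c$.

\subsection{A basic observation}
Let $\Xh=(G\times\SL_2(\Zh))/\Gamma$, with $\Gamma$ embedded diagonally. This is a compact extension of $X$ on which $U$ acts freely. A point $(g,\iota)\Gamma$ determines the lattice $\Lambda=g\Z^2$ and a homomorphism $\chi:\Lambda\to\Zh$, where $\chi(gv)$ is the first coordinate of $\iota v$. For $q\in\N$ put
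\[
\Lambda_q=\{v\in\Lambda:\ q\mid\chi(v)\}.
\]
The quotient $\Lambda/\Lambda_q$ is cyclic of order $q$.

For $\rho\in\Q_{>0}$ let $D_\rho=\operatorname{diag}(\rho,1)$. Let the columns of $B$ be a positively oriented basis of $\{v\in\Q^2:\iota v\in D_\rho\Zh^2\}$, so that $\det B=\rho$, and set
\[
T_\rho\big((g,\iota)\Gamma\big)=\big(\rho^{-1/2}a(\rho^\beta)gB,\ D_\rho^{-1}\iota B\big)\Gamma .
\]
This is an action of $\Q_{>0}$ on $\Xh$ by homeomorphisms. For $q\in\N$, the map $T_q$ replaces $\Lambda$ by $q^{-1/2}a(q^\beta)\Lambda_q$ and $\chi$ by $\chi/q$. If $h\in G$ and both $k$ and $D_\rho^{-1}kD_\rho$ lie in $\SL_2(\Zh)$, then
\begin{equation}\label{commute}
T_\rho\big((h,k)\hat x\big)=\big(a(\rho^\beta)h\,a(\rho^\beta)^{-1},\ D_\rho^{-1}kD_\rho\big)\,T_\rho\hat x .
\end{equation}

Let $\cL$ be the compact space of $1$-Lipschitz functions $\R\to[-1,1]$, with the topology of locally uniform convergence. Put $Y=\Xh\times\Zh\times\cL$, let $U$ act on the first factor, and define
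\[
T_q(\hat x,\fn,b)=\big(T_q\hat x,\ q\fn,\ b(\cdot+\log q)\big)\qquad(q\in\N).
\]
Then $T_q$ is a homeomorphism of $Y$ onto the open, closed and $U$-invariant set $\{q\mid\fn\}$. Given $\alpha\in\R$ and $b\in\cL$, put
\[
z_n=\Big(\big(a(n^\kappa)u(n\alpha),1\big)\Gamma,\ n,\ b(\cdot+\log n)\Big)\in Y .
\]

\begin{lemma}[Basic Lemma]\label{basic}
We have $T_qz_n=z_{qn}$ for all $q,n\in\N$.
\end{lemma}

\begin{proof}
We may take $B=D_q=q^{1/2}a(q)^{-1}$, and $a(q^\beta n^\kappa)u(n\alpha)a(q)^{-1}=a((qn)^\kappa)u(qn\alpha)$.
\end{proof}

\subsection{The limit measures}\label{limits}
Fix data as in Theorem~\ref{main}, together with an arbitrary sequence $b_i\in\cL$. Form the points $z_n$ from $\alpha_i$ and $b_i$, and put
\[
\mu_i=\frac1{\log(N_i/N_i')}\sum_{N_i'<n\le N_i}\frac1n\,\delta_{z_n}.
\]
After passing to a subsequence, $\mu_i$ converges weak$^*$ to a measure $\mu$. We will see in Proposition~\ref{vectors} that $\mu(Y)=1$. Since $N_i/N_i'\to\infty$, Lemma~\ref{basic} gives
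\begin{equation}\label{conformal}
\mu(T_qE)=\mu(E)/q\qquad\text{for all }q\in\N\text{ and Borel }E\subset Y .
\end{equation}

For a finite set $\cP$ of primes, let $\lambda_\cP$ be the probability measure $\lambda_\cP(n)=n^{-1}\prod_{p\in\cP}(1-1/p)$ on the positive integers whose prime factors all lie in $\cP$. Let $Y^\cP\subset Y$ be the set where no prime of $\cP$ divides $\fn$.

\begin{lemma}\label{resample}
Let $\mu'$ be a probability measure satisfying \eqref{conformal}. If $y$ has law $\mu'(\,\cdot\mid Y^\cP)$ and $n$ is independent of $y$ with law $\lambda_\cP$, then $T_ny$ has law $\mu'$.
\end{lemma}

\begin{proof}
The sets $T_nY^\cP$ are disjoint. They cover $Y$ up to a null set, because $\mu'\{p^k\mid\fn\}=p^{-k}$. Now apply \eqref{conformal} to each of them.
\end{proof}

\subsection{The structure and method of the proof}
\begin{enumerate}
\item[Step 1.] In \S\ref{nonacc} we show that $\mu$ does not accumulate in the cusp. We also show that, for a typical point, no quadratic form of small height vanishes modulo $p$ on $\Lambda_p$ for too many primes $p$.
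\item[Step 2.] In \S\ref{divisors} we construct a small integer that has suitable divisors at nearly every scale.
\item[Step 3.] In \S\ref{invariance} we combine these facts to prove that $\mu$ is $U$-invariant.
\item[Step 4.] In \S\ref{proofmain} we conclude by the classification of $U$-invariant measures on $X$.
\end{enumerate}

The idea of Step 3 is as follows. If $q$ and $q'$ are primes of nearly the same size, then $\mu$ has nearly the same leafwise measure along $U$ at $T_qy$ and at $T_{q'}y$. When these leafwise measures have no small periods, two such points cannot be separated by a small, definite translation along $U$. We test this at many scales by applying further maps $T_\rho$, and find many pairs $q,q'$ whose points are extremely close in the $U$-direction. Each pair yields an integral quadratic form. For $\beta>2$ there are too few such forms, in view of Step 1.

The use of leafwise measures together with Hecke recurrence comes from Lindenstrauss \cite{Li}. The Diophantine separation of Hecke translates comes from Bourgain and Lindenstrauss \cite{BL}. Quantitative recurrence also plays a role in \cite{EL2}. Unlike the measures in those papers, $\mu$ is not known beforehand to be invariant under any diagonal element; we have only \eqref{conformal}. Obtaining such an exact dilation rule from logarithmic averaging follows Tao \cite{Ta}. Lemma~\ref{count} iterates a factorization device going back to Erd\H os \cite{Er}, and Lemma~\ref{pool} is in the spirit of Maier and Tenenbaum \cite{MT}.

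\section{Non-accumulation}\label{nonacc}

\subsection{Divisors of lattice vectors}
Fix $\alpha\in\R$, and write $r(w)\in\Z$ for the first coordinate of $w\in u(\alpha)\Z^2$. For $A,B>0$ let $\cW(A,B)$ be the set of primitive vectors $w\in u(\alpha)\Z^2$ that lie in $[-A,A]\times[-B,B]$ and have $r(w)\neq0$.

The condition $n\mid r(w)$ defines a sublattice of covolume $n$. A symmetric convex body containing two independent vectors of a lattice contains $O(\text{area}/\text{covolume})$ of its points. Therefore
\begin{equation}\label{prim}
\#\{w\in\cW(A,B):\ n\mid r(w)\}\ll1+AB/n .
\end{equation}

Given also a real $N\ge2$, put $\sigma=AB/N$. Let $\omega_\ell(m)$ be the number of primes $p\le e^\ell$ dividing $m$, and define
\[
E(\ell,M)=\frac1N\#\big\{n\in(N,2N]:\ n\mid r(w),\ \omega_\ell(r(w)/n)\ge M\text{ for some }w\in\cW(A,B)\big\}.
\]
We write $E_0$ for $E(\ell,0)$, which does not depend on $\ell$.

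\begin{lemma}\label{count}
Fix $D\ge1$ and $k\in\N$. Let $N$ be large and $A\le N^D$. The following bounds are uniform in $\alpha$.
\begin{enumerate}
\item[(a)] If $2\le\ell\le(\log N)^{9/10}$, $\ell\le L\le(\log N)^D$ and $M\ge1$, then
\[
E(\ell,M)\ll_{D,k}(1+\sigma)\Big(L^{-1}+L^8\big((\log\ell)/M\big)^k\Big).
\]
\item[(b)] If $\sigma\ge(\log N)^{-D}$, then $E_0\ll_D\sigma^{2/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\ge0$ be an integer, and let $\ell\ge2$, $2\le\ell'\le(\log N)^{2D}$, $M,M'\ge1$ and $2\le y\le\exp((\log N)^{19/20})$. We claim that
\begin{equation}\label{step}
E(\ell,M)\le E(\ell',M')+O_{D,j}\left(\frac{\log y}{\ell'}+\frac{M'}{M^j}\Big(\frac{e^{j\ell}}y+\sigma\ell'(\log\ell)^j\Big)\right),
\end{equation}
and that for $j=0$ the left side may be replaced by $E_0$.

First, the number of $n\in(N,2N]$ with no prime factor in $(y,e^{\ell'}]$ is $O_D(N\log y/\ell')$. For $e^{\ell'}\le2N$ this is the upper bound sieve. Otherwise it follows from the bound $O(x\exp(-\log x/(2\log y)))$ for the number of integers up to $x$ with no prime factor above $y$ \cite[III.5]{Te}.

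Now let $n=pn'$, with $y<p\le e^{\ell'}$, be counted by $E(\ell,M)$ through the vector $w$, and suppose that it is not counted by $E(\ell',M')$. Then $p$ divides $r(w)/n'$ and $\omega_{\ell'}(r(w)/n')\le M'+1$. So each pair $(n',w)$ accounts for at most $2M'$ values of $n$. We also have $\omega_\ell(r(w)/n')\ge M$. By \eqref{prim}, the number of such $w$ for a given $n'$ is at most
\[
M^{-j}\sum_{p_1,\dots,p_j\le e^\ell}\#\big\{w:\ n'\operatorname{lcm}(p_1,\dots,p_j)\mid r(w)\big\}
\ll_jM^{-j}\Big(e^{j\ell}+\frac{\sigma N}{n'}(\log\ell)^j\Big).
\]
Summing over $Ne^{-\ell'}<n'\le2N/y$ proves \eqref{step}.

Next we show that
\begin{equation}\label{tail}
E(\ell,\ell^3)\ll_D(1+\sigma)/\ell\qquad\text{for all }\ell\ge2 .
\end{equation}
If $\ell^3>D\log_2N$, the left side is zero, since $0<|r(w)|\le N^D$. Otherwise we apply \eqref{step} with $j=4$, $y=e^{4\ell}$, $\ell'=\ell^2$ and $M'=\ell^6$, and get
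\[
E(\ell,\ell^3)\le E(\ell^2,\ell^6)+O_D((1+\sigma)/\ell).
\]
Iterating this inequality gives \eqref{tail}.

Part (a) follows from \eqref{step} with $j=k$, $y=e^{k\ell}$, $\ell'=L^2$ and $M'=L^6$, together with \eqref{tail}.

For (b) we may assume that $\sigma$ is small. Put $L=\sigma^{-9/20}$. By \eqref{step} with $j=0$, $y=1/\sigma$, $\ell'=L$ and $M'=L^{1/3}$,
\[
E_0\le E(L,L^{1/3})+O_D(\sigma^{2/5}).
\]
Let $\ell=\min(L,(\log N)^{9/10})$. If $\ell<L$, a nonzero integer of size at most $N^D$ has at most $D(\log N)^{1/10}\le L^{1/3}/2$ prime factors above $e^\ell$. So in either case $E(L,L^{1/3})\le E(\ell,L^{1/3}/2)$. This is $O_D(1/L)$ by (a) with $k=30$.
\end{proof}

The next lemma is the only place where the Diophantine condition enters.

\begin{lemma}\label{imprim}
There is $D_0$, depending only on $\kappa,\nu,c$, with the following property. Let $A$ and $B$ be fixed positive multiples of $N^{1+\kappa/2}$ and $N^{-\kappa/2}$. Then, as $N\to\infty$,
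\[
\sum_{f>(\log N)^{D_0}}\tau(f)\sum_{w\in\cW(A/f,B/f)}\tau(|r(w)|)=o(N),
\]
uniformly over all $\alpha$ such that $\|r\alpha\|\ge cr^{-\nu}$ for $1\le r\le N^{\kappa/2+c}$.
\end{lemma}

\begin{proof}
Choose $0<\epsilon<\min(c,1)$ with $\nu(\kappa/2+\epsilon)<1+\kappa/2-\epsilon$. If $f>N^{1-\epsilon}$, a vector of $\cW(A/f,B/f)$ would give $1\le r\ll N^{\kappa/2+\epsilon}$ with $\|r\alpha\|\ll N^{-1-\kappa/2+\epsilon}$. This is impossible for large $N$.

For the other $f$ we use the inequality $\tau(r)\ll_j\sum_{d\mid r,\ d\le r^{1/j}}\tau(d)^j$ of Landreau \cite{La}. By \eqref{prim}, the inner sum is
\[
\ll_jA^{2/j}+f^{-2}N(\log N)^{2^j}.
\]
It remains to choose $j$ so large that $A^{2/j}\ll N^{\epsilon/2}$, and to put $D_0=2^j+1$.
\end{proof}

\subsection{Special vectors}

\begin{proposition}\label{vectors}
\textup{(a)} For $X_1,X_2>0$ let $O\subset Y$ be the set where $\Lambda$ has a nonzero vector in $(-X_1,X_1)\times(-X_2,X_2)$. Then
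\[
\mu(O)\le\limsup_i\mu_i(O)\ll(X_1X_2)^{2/5}.
\]
In particular the $\mu_i$ are tight and $\mu(Y)=1$.

\textup{(b)} Fix $D\ge1$. Consider the set where $\Lambda$ has a primitive vector $v$ such that $|v|<H^D$ and $\chi(v)$ is divisible by at least $H^{1/2}$ primes $p\le H$. Its $\mu$-measure tends to $0$ as $H\to\infty$.
\end{proposition}

\begin{proof}
Both sets are open. So it is enough to bound the proportion of $n\in(N,2N]$ for which $z_n$ lies in them, where $N\le N_i$ is large.

The vectors of the lattice of $z_n$ are $v=(n^{-\kappa/2}m,\ n^{\kappa/2}(mn\alpha+k))$ with $m,k\in\Z$, and $\chi(v)=m$. Suppose that $v$ is primitive and lies in the box of (a). For large $N$ we have $m\ne0$. Put
\[
f=\gcd(n,k),\qquad A=X_1(2N)^{1+\kappa/2},\qquad B=X_2N^{-\kappa/2},
\]
so that $\sigma=AB/N\asymp X_1X_2$. Then $w=f^{-1}(mn,mn\alpha+k)$ lies in $\cW(A/f,B/f)$, and $r(w)=m\cdot(n/f)$. By Lemma~\ref{imprim}, only $o(N)$ values of $n$ arise with $f>(\log N)^{D_0}$. For each smaller $f$ we apply Lemma~\ref{count} to $(N/f,A/f,B/f)$, for which the parameter $\sigma$ becomes $\sigma/f$. Part (b) of that lemma bounds the total proportion by
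\[
O\Big(\sum_ff^{-1}(\sigma/f)^{2/5}\Big)+o(1).
\]
This proves (a). Tightness follows from Mahler's criterion.

For (b) take $X_1=X_2=H^D$. By the same bound, the terms with $f>H^{3D}$ contribute $O(H^{-2D/5})+o(1)$. For $f\le H^{3D}$ we use Lemma~\ref{count}(a) with $\ell=\log H$, $M=H^{1/2}$, $L=H^{3D}$ and $k$ large. These terms contribute $O_D(H^{-D}\log H)$.
\end{proof}

\subsection{Special quadratic forms}\label{forms}
A \emph{form at} $z\in Y$ is a quadratic form $Q$ on $\R^2$ with integer values on $\Lambda$. It is \emph{primitive} if these values have no common factor. Its \emph{height} is $\max_{|v|=1}|Q(v)|$. A prime $p$ is \emph{aligned} with $Q$ if $p$ divides all values of $Q$ on $\Lambda_p$.

If $Q=Ax^2+Bxy+Cy^2$, and similarly for $Q'$, then
\[
\Res(Q,Q')=(AC'-A'C)^2-(AB'-A'B)(BC'-B'C).
\]
The resultant, the discriminant, and the determinant of the coefficients of three forms are all invariant under $G$. For forms at $z$ they are therefore integers, and we may estimate them in any unimodular coordinates. Moreover,
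\begin{equation}\label{divis}
s\mid\Res(Q,Q')\quad\text{and}\quad s\mid\det(Q,Q',Q'')
\end{equation}
whenever $s$ divides all values on $\Lambda_s$ of the forms involved. To see this, use a basis of $\Lambda$ whose first vector lies in $\Lambda_s$.

\begin{proposition}\label{heavy}
Fix $D\ge1$ and $0<\theta<1/2$. Call a form \emph{$H$-heavy} if it is primitive, has height at most $H^D$, and is aligned with at least $H^{1/2+\theta}$ primes $p\le H$. Then the $\mu$-measure of the set of points carrying an $H$-heavy form tends to $0$ as $H\to\infty$.
\end{proposition}

\begin{proof}
A primitive form that is reducible over $\Q$ equals $\pm\det(\cdot,v_1)\det(\cdot,v_2)$ with $v_1,v_2\in\Lambda$ primitive. Its height is at least $|v_1||v_2|/2$, and each aligned prime divides $\chi(v_1)$ or $\chi(v_2)$. By Proposition~\ref{vectors}(a) we may assume that $\Lambda$ has no nonzero vector shorter than $1/H$. Proposition~\ref{vectors}(b) then disposes of the reducible forms.

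For the irreducible forms put $H_1=H^{2D+4}$ and $H_2=\exp(H^\theta)$, and let $\cP$ be the set of primes in $(H_1,H_2]$. Give the prime $p$ the mass $-\log(1-1/p)$. The total mass of $\cP$ is $\Sigma\sim\theta\log H$. Fix $y\in Y$, with lattice $\Lambda$. By Lemma~\ref{resample} it suffices to show that
\[
\lambda_\cP\{n:\ T_ny\text{ carries an irreducible $H$-heavy form}\}=o(1)
\]
uniformly in $y$. The mean of $\log n$ is $O(\log H_2)$, so we may restrict to $\log n\le I$, where $I=H^\theta\log H$.

Let $Q_n$ be an irreducible $H$-heavy form at $T_ny$. Pull it back to $\Lambda_n$ and multiply it by a divisor $c_n$ of $n^2$, so as to obtain a primitive form $Q$ at $y$. The height of $Q$ is at most $H^Dn^{\beta+1}=e^{O(I)}$, and $Q$ is aligned with the same primes $p\le H$ as $Q_n$. We have
\[
\disc Q_n=n^2c_n^{-2}\disc Q,\qquad0<|\disc Q_n|\le4H^{2D}<H_1 .
\]
If a prime $p\mid n$ were not aligned with $Q$, then $p\nmid c_n$, and so $p^2\mid\disc Q_n$. This is impossible. Thus all prime factors of $n$ lie in the set $\cP_Q$ of primes of $\cP$ aligned with $Q$.

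Let $\cF$ be the set of all forms $Q$ obtained in this way, taken up to sign. Two distinct members have a nonzero resultant, so by \eqref{divis} they share $O(I)$ aligned primes. Choose exactly $h=\lceil H^{1/2+\theta}\rceil$ aligned primes $p\le H$ for each member. The Cauchy--Schwarz inequality gives
\[
(|\cF|h)^2\le H\big(|\cF|h+O(|\cF|^2I)\big).
\]
As $HI=o(h^2)$, it follows that $|\cF|\le H$. If $\Sigma_Q$ denotes the mass of $\cP_Q$, we deduce that
\[
\sum_{Q\in\cF}\Sigma_Q\le\Sigma+O(H^2I/H_1)\le\Sigma+1 .
\]

Apart from the $O(I)$ primes dividing $\disc Q$, every prime of $\cP_Q$ splits in $\Q(\sqrt{\disc Q})$. The character $\psi$ of this field has conductor at most $H_1$, so $L(t,\psi)\ll\log H_1$ for $t>1$. Hence
\[
\sum_{p\le H_2}\frac{\psi(p)}p=\log L\Big(1+\frac1{\log H_2},\psi\Big)+O(1)\le\log\log H_1+O(1)=o(\Sigma).
\]
This gives $\Sigma_Q\le3\Sigma/5$ for large $H$. The probability in question is therefore at most
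\[
o(1)+e^{-\Sigma}+\sum_{Q\in\cF}e^{-\Sigma}\big(e^{\Sigma_Q}-1\big)\le o(1)+(\Sigma+1)e^{-2\Sigma/5}=o(1).\qedhere
\]
\end{proof}

\section{Divisors at nearly every scale}\label{divisors}

An integer is \emph{$P$-smooth} if it has no prime factor above $P$. Write $\lambda=\lambda_\cP$ when $\cP$ is the set of all primes up to $P$.

\begin{lemma}\label{pool}
For every $\eta\in(0,1)$ there are $C_1,\epsilon_1>0$ such that the following holds for all large $P$ and all $J\in\N$. Let $\cG_0,\dots,\cG_{J-1}\subset\N$ satisfy $\lambda(\cG_j)\ge1-\epsilon_1$. Then there is a $P$-smooth integer $s_0\le P^{C_1}$ that has a divisor in $\cG_j\cap[e^h,e^{h+1})$ for all but at most $\eta J\log P$ of the integer pairs $(j,h)$ with $0\le j<J$ and $0\le h<\lfloor\log P\rfloor$. Moreover, $\lambda\{d>P^{C_1}\}\le1/10$.
\end{lemma}

\begin{proof}
Let $d_1,d_2,d_3$ be independent with law $\lambda$. For each prime $p\le P$ select one of the three uniformly and independently, and take its $p$-part. The product $d$ of the selected parts divides $d_1d_2d_3$ and has law $\lambda$. Let $d'$ come from a second, independent selection from the same triple. For $|t|\le1$,
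\begin{align*}
\Ex(d/d')^{it}&=\prod_{p\le P}\Big(\frac13+\frac23\Big|\frac{1-1/p}{1-p^{-1+it}}\Big|^2\Big)\\
&\ll\exp\Big(-\frac43\sum_{p\le P}\frac{1-\cos(t\log p)}p\Big)\ll(1+|t|\log P)^{-4/3}.
\end{align*}
Any real random variable $\xi$ satisfies $\Prob(|\xi|\le1)\ll\int_{-1}^1|\Ex e^{it\xi}|\,dt$. Let $W_h$ be the conditional probability, given the triple, that $d\in[e^h,e^{h+1})$. Then
\[
\sum_h\Ex W_h^2\le\Prob\big(|\log(d/d')|\le1\big)\ll1/\log P .
\]
So all but $\frac\eta8\log P$ values of $h$ satisfy $\Ex W_h^2\ll\eta^{-1}(\log P)^{-2}$.

For $0\le h<\lfloor\log P\rfloor$ we have $\lambda([e^h,e^{h+1}))\ge c_1/\log P$, with $c_1>0$ absolute. Put $\epsilon_1=c_1\eta/16$. Then for each $j$, all but $\frac\eta8\log P$ of these values of $h$ satisfy
\[
\lambda\big(\cG_j\cap[e^h,e^{h+1})\big)\ge\frac{c_1}{2\log P}.
\]
For a pair $(j,h)$ satisfying both conditions, the Cauchy--Schwarz inequality shows that $d_1d_2d_3$ has a divisor in $\cG_j\cap[e^h,e^{h+1})$ with probability $\gg\eta$.

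Let $s_0$ be the product of $k$ independent copies of $d_1d_2d_3$, where $k=k(\eta)$ is so large that each such pair fails with probability at most $\eta/8$. The expected number of failing pairs is at most $\frac38\eta J\log P$. Also $\Ex\log d_1\ll\log P$, so $\Ex\log s_0\ll k\log P$. All assertions now follow from Markov's inequality.
\end{proof}

\section{$U$-invariance}\label{invariance}

\begin{theorem}\label{Uinv}
The measure $\mu$ is $U$-invariant.
\end{theorem}

\subsection{Leafwise measures}
We use the following facts from \cite[\S6]{EL}. On a conull set $Y'\subset Y$ there is a measurable family $\mu_z$ of Radon measures on $\R$, each with $0$ in its support, which describes the conditional measures of $\mu$ on pieces of $U$-orbits. The family is unique almost everywhere up to scalar factors. We normalize it by $\int\varphi\,d\mu_z=1$, for a fixed $\varphi\in C_c(\R)$ with $\varphi\ge0$ and $\varphi(0)>0$. Then:
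\begin{itemize}
\item if $z,u(r)z\in Y'$, then $\mu_{u(r)z}$ is proportional to $\mu_z(\cdot+r)$;
\item $\mu_z([-t,t])$ grows at most polynomially in $t$;
\item $\mu$ is $U$-invariant if almost every $\mu_z$ is a multiple of Lebesgue measure.
\end{itemize}
By uniqueness, \eqref{commute} and \eqref{conformal},
\begin{equation}\label{dilate}
\mu_{T_qz}\text{ is proportional to the dilate of }\mu_z\text{ by }q^\beta .
\end{equation}
We may assume that $T_q^{-1}Y'=Y'$ and that \eqref{dilate} holds on all of $Y'$, for every $q\in\N$.

Call $r$ a \emph{period} of $z$ if $\mu_z(\cdot+r)$ is proportional to $\mu_z$. The periods form a closed subgroup of $\R$. If this subgroup is $\R$, then $\mu_z$ has an exponential density, and the growth bound forces this density to be constant. Let $Y_0\subset Y'$ be the set where the group of periods is discrete. We assume that $\mu(Y_0)>0$ and derive a contradiction. By \eqref{dilate}, $T_q^{-1}Y_0=Y_0$. Hence $\mu_0=\mu(\,\cdot\mid Y_0)$ satisfies \eqref{conformal}.

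Let $B_\delta$ be the set of upper triangular matrices in $G$ whose entries are within $\delta$ of those of the identity. For $y\ge1$, conjugation by $a(y)$ maps $B_\delta$ into itself.

\begin{lemma}\label{nopair}
For every $\epsilon>0$ there are a compact set $K\subset Y_0$ with $\mu_0(K)>1-\epsilon$, numbers $r_0,\delta\in(0,1/10)$ and an integer $m_0$, such that no two points $z=(\hat x,\fn,b)$ and $z'=(\hat x',\fn',b')$ of $K$ satisfy all of the following.
\begin{enumerate}
\item[(i)] $\mu_{z'}$ is proportional to the dilate of $\mu_z$ by a factor $t$ with $|\log t|\le\beta\delta$.
\item[(ii)] $\fn\equiv\fn'\pmod{m_0}$ and $\sup|b-b'|\le\delta$.
\item[(iii)] $\hat x'=(h'u(r)h^{-1},k)\hat x$, where $h,h'\in B_\delta$, $k\equiv1\pmod{m_0}$ and $e^{-3\beta}r_0\le|r|\le r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lusin's theorem we can choose $K$ and $r_0$ so that $z\mapsto\mu_z$ is continuous on $K$ and no point of $K$ has a period in $(0,r_0]$. Suppose that a pair as above exists for $\delta=1/j$ and $m_0=j!$, for every large $j$. By compactness we obtain $z,u(r)z\in K$ with $0<|r|\le r_0$ and $\mu_{u(r)z}=\mu_z$. Then $|r|$ is a period of $z$, a contradiction.
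\end{proof}

\subsection{Choice of parameters}
Put $\theta=\min(1,\beta-2)/20$. Let $\mathsf H(t)=-t\log t-(1-t)\log(1-t)$, and choose $0<\eta<1/20$ such that
\begin{equation}\label{eta}
\eta+\mathsf H(5\eta)+5\eta\log(e^\beta+1)\le\theta/8 .
\end{equation}
Let $C_1,\epsilon_1$ be given by Lemma~\ref{pool}, and fix an integer $J\ge\max(2C_1/\eta,48C_1/\theta)$. The parameter $P$ will be large in terms of all other choices. Put
\[
S=P^J,\qquad R=S^{1+2\theta},\qquad L=\lfloor\log S\rfloor .
\]
Consider the following independent random variables:
\begin{itemize}
\item a point $y$ with law $\mu_0(\,\cdot\mid Y^\cP)$, where $\cP$ is the set of primes up to $R$;
\item a $P$-smooth integer $d_0$ with law $\lambda$;
\item primes $p_1,\dots,p_J\in(P,P^{1+\eta}]$ and a prime $q\in(S^{1+\theta},R]$, each chosen with probability proportional to its reciprocal.
\end{itemize}
Write $\pi_j=p_1\cdots p_j$, $s=\pi_J$ and $y_0=T_{d_0}y$. Note that $S\le s\le S^{1+\eta}$.

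By Mertens' estimates, the laws of $d_0$ and of $d_0\pi_jq$, for $0\le j<J$, are at most $C_2\lambda_\cP$, where $C_2$ does not depend on $P$. By Lemma~\ref{resample}, the laws of $y_0$ and of $T_{d_0\pi_jq}y$ are then at most $C_2\mu_0$. We apply Lemma~\ref{nopair} with $\epsilon=\eta^2\min(1,\epsilon_1)/(10JC_2)$, and define
\[
\cG_j=\big\{d:\ \Prob_q(T_{d\pi_jq}y\notin K)\le\eta^2\big\}.
\]
Here $\Prob_q$ denotes probability over $q$ alone.

For large $P$ we can fix $y,d_0,p_1,\dots,p_J$ so that the following hold.
\begin{enumerate}
\item[(G1)] $d_0\le P^{C_1}$, $\Prob_q(T_qy_0\notin K)\le\eta$, and $\lambda(\cG_j)\ge1-\epsilon_1$ for all $j<J$.
\item[(G2)] Every primitive form at $y_0$ of height at most $R^{\beta+2}$ is aligned with fewer than $R^{1/2+\theta}$ primes $p\le R$.
\item[(G3)] The lattice $\Lambda$ of $y_0$ has no nonzero vector $v=(v_1,v_2)$ with $|v|\le R^{\beta+2}$ and $|v_1v_2|\le S^{-\theta}$.
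\end{enumerate}
Indeed, (G1) fails with probability at most $3/10$, by Lemma~\ref{pool} and Markov's inequality. Condition (G2) fails with probability $o(1)$ by Proposition~\ref{heavy}. The same is true of (G3) by Proposition~\ref{vectors}(a), because the region in question is covered by $O(\log S)$ boxes of area $O(S^{-\theta})$.

From now on only $q$ is random. Implied constants may depend on everything chosen before $P$.

\subsection{Most primes have a partner}
Let $s_0$ be given by Lemma~\ref{pool} for the sets $\cG_j$. Call an integer $i\in[0,L]$ \emph{covered} if there are $j<J$ and a divisor $d\in\cG_j$ of $s_0$ such that
\[
\rho_i=d\pi_j/d_0\quad\text{satisfies}\quad\rho_i\ge1\quad\text{and}\quad e^{i-2}\le\rho_i\le e^i .
\]
For each covered $i$ we fix one such choice, and write $z_i(q)=T_{d\pi_jq}y$.

The intervals $\log(\pi_j/d_0)+[h,h+1)$, with $0\le j<J$ and $0\le h<\lfloor\log P\rfloor$, are disjoint. They lie in $[-C_1\log P,(1+\eta)\log S]$. By the choice of $J$ and $s_0$, at least $(1-3\eta)\log S$ of them lie in $[0,L-1]$ and contain $\log(d\pi_j/d_0)$ for some divisor $d\in\cG_j$ of $s_0$. Such an interval $[t,t+1)$ shows that $\lceil t\rceil+1$ is covered. Hence at least $(1-3\eta)\log S$ integers are covered.

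Let $I(q)$ be the set of covered $i$ with $z_i(q)\in K$. Call $q$ \emph{good} if $T_qy_0\in K$ and $I(q)$ omits at most $5\eta(L+1)$ integers of $[0,L]$. By (G1), the definition of $\cG_j$ and Markov's inequality, $q$ is good with probability at least $1-2\eta$.

The image of $K$ in $X$ is covered by finitely many sets $B_\delta u([0,r_0])g_*x_0$. For each good $q$ we may therefore write the $\Xh$-component of $T_qy_0$ as $(g_q,\iota_q)\Gamma$, where
\[
g_q=h_qu(\xi_q)g_*,\qquad h_q\in B_\delta,\quad\xi_q\in[0,r_0].
\]
The \emph{label} of $q$ consists of the following data:
\begin{itemize}
\item $g_*$, the residue of $q$ modulo $m_0$, and $\lfloor\delta^{-1}\log q\rfloor$;
\item the residue of $\iota_q$ modulo $m_0d_0s_0$;
\item the sublattice of those $v\in\Z^2$ for which $s$ divides the first coordinate of $\iota_qv$;
\item the set $I(q)$.
\end{itemize}
There are at most $2s$ possible sublattices. So the number of labels is
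\begin{equation}\label{labels}
\ll(\log S)\,P^{6C_1}S^{1+\eta}e^{\mathsf H(5\eta)L}.
\end{equation}
Call two distinct good primes $q,q'$ \emph{partners} if they have the same label and $|\xi_q-\xi_{q'}|\le S^{-\beta}$.

\begin{lemma}\label{many}
The number of primes that have a partner is $\gg S^{1+\theta}$.
\end{lemma}

\begin{proof}
Let $q,q'$ have the same label, and let $i\in I(q)$. We claim that
\begin{equation}\label{gap}
|\xi_q-\xi_{q'}|\notin\big[r_0e^{-\beta(i+1)},\,r_0e^{-\beta i}\big].
\end{equation}
The points $z_i(q)$ and $z_i(q')$ lie in $K$. They satisfy (i) and (ii) of Lemma~\ref{nopair}, by \eqref{dilate} and because $|\log(q'/q)|\le\delta$ and $q\equiv q'\pmod{m_0}$.

Put $k=\iota_{q'}\iota_q^{-1}$. Then $k\equiv1\pmod{m_0d_0s_0}$, and its upper right entry is divisible by $s$. The integer $s$ is coprime to $m_0d_0s_0$ once $P>m_0$. It follows that $D_{\rho_i}^{-1}kD_{\rho_i}$ lies in $\SL_2(\Zh)$ and is congruent to $1$ modulo $m_0$. By \eqref{commute}, the $\Xh$-components of $z_i(q)$ and $z_i(q')$ differ by
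\[
\Big(h'\,u\big(\rho_i^\beta(\xi_{q'}-\xi_q)\big)\,h^{-1},\ D_{\rho_i}^{-1}kD_{\rho_i}\Big)\qquad\text{with }h,h'\in B_\delta .
\]
If \eqref{gap} failed, condition (iii) of Lemma~\ref{nopair} would hold as well. This proves the claim.

Now fix a label, and consider the set of values $\xi_q$ with that label. It has diameter at most $r_0$. Take any subset of diameter at most $r_0e^{-\beta i}$. If $i\in I(q)$, then \eqref{gap} shows that its diameter is at most $r_0e^{-\beta(i+1)}$. Otherwise we can split it into at most $e^\beta+1$ parts of that diameter. Doing this for $i=0,\dots,L$, we divide the values into at most $(e^\beta+1)^{5\eta(L+1)}$ parts of diameter at most $S^{-\beta}$.

By \eqref{eta}, \eqref{labels} and the choice of $J$, the good primes thus fall into at most $S^{1+\theta/2}$ classes, and any two primes in one class are partners. Each single prime has probability $O(S^{-1-\theta})$. Hence the good primes without a partner have total probability $o(1)$. Those with a partner have probability at least $1/2$, and the lemma follows.
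\end{proof}

\subsection{Few primes have a partner}
The next lemma contradicts Lemma~\ref{many}, and so completes the proof of Theorem~\ref{Uinv}. It is here that we need $\beta>2$.

\begin{lemma}
The number of primes that have a partner is $O(S^{1-3\theta}\log S)$.
\end{lemma}

\begin{proof}
Let $q,q'$ be partners. Recall that $\Lambda$ is the lattice of $y_0$, so that $g_q\Z^2=q^{-1/2}a(q^\beta)\Lambda_q$. The linear map
\[
\gamma=(q'/q)^{1/2}\,a(q'^\beta)^{-1}\,g_{q'}g_q^{-1}\,a(q^\beta)
\]
sends $\Lambda_q$ onto $\Lambda_{q'}$. Since the labels agree, it also sends $\Lambda_{qs}$ onto $\Lambda_{q's}$. Thus $q\gamma\Lambda\subset\Lambda_{q'}$ and $q\gamma\Lambda_s\subset\Lambda_s$. It follows that
\[
Q(v)=\det(v,q\gamma v)
\]
is a form at $y_0$ whose values are divisible by $q'$ on $\Lambda_{q'}$ and by $s$ on $\Lambda_s$.

The determinant of $q\gamma$ is $qq'$, which is divisible by $q'$ exactly once. So $q\gamma$ is not a scalar modulo $q'$, and $Q$ is not divisible by $q'$. In particular $Q\neq0$, and $q'$ is aligned with the primitive form proportional to $Q$.

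We have
\[
a(q^\beta)\gamma\,a(q^\beta)^{-1}=(q'/q)^{1/2}a\big((q/q')^\beta\big)\,h_{q'}\,u(\xi_{q'}-\xi_q)\,h_q^{-1}.
\]
This matrix is bounded, and its lower left entry is $O(S^{-\beta})$. Put $j=\lfloor\log q\rfloor$. In the coordinates $(x,y)=a(e^{\beta j})v$ we therefore get
\begin{equation}\label{coeff}
Q=Ax^2+Bxy+Cy^2,\qquad A\ll RS^{-\beta},\quad B,C\ll R .
\end{equation}
In particular $Q$ has height $O(R^{\beta+1})$.

Fix $j$, and let $\cF$ be the set of forms $Q$ arising from partners with $\lfloor\log q\rfloor=j$. We show that $\cF$ meets only $O(S^{1/2-6\theta})$ lines through the origin. Recall that $\beta\ge2+20\theta$.

By \eqref{coeff}, the determinant of any three forms of $\cF$ is $O(R^3S^{-\beta})=O(S^{1-14\theta})$. By \eqref{divis} it is divisible by $s\ge S$, so it vanishes. Thus $\cF$ spans a space of dimension at most two, and we may assume that the dimension is exactly two. The forms at $y_0$ in this plane whose values on $\Lambda_s$ are divisible by $s$ make up a lattice. Let $Q_1,Q_2$ be a basis of it. For $Q,Q'\in\cF$ let $\Delta(Q,Q')$ be the determinant of their coordinates in this basis. Then
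\begin{equation}\label{res}
\Delta(Q,Q')^2\,|\Res(Q_1,Q_2)|=|\Res(Q,Q')|\ll R^4S^{-\beta}.
\end{equation}

Suppose first that $\Res(Q_1,Q_2)=0$, and take independent $Q,Q'\in\cF$. They have a common rational linear factor, so
\[
Q=\det(\cdot,w)\,l,\qquad Q'=\det(\cdot,w)\,l',
\]
where $w\in\Lambda$ is primitive and $l,l'$ are independent linear forms, integral on $\Lambda$. Let $(x,y)$ be the coordinates of $w$. Up to sign, the three minors
\[
AB'-A'B,\qquad AC'-A'C,\qquad BC'-B'C
\]
are $y^2$, $xy$ and $x^2$, each multiplied by the nonzero integer $\det(l,l')$. By \eqref{coeff} we get $x,y\ll R$ and $xy\ll R^2S^{-\beta}\le S^{-16\theta}$. Diagonal matrices in $G$ preserve the product of the coordinates, and $|w|\ll R^{1+\beta/2}$. This contradicts (G3).

So $\Res(Q_1,Q_2)$ is a nonzero multiple of $s$, and \eqref{res} gives
\[
|\Delta(Q,Q')|\ll\big(R^4S^{-\beta-1}\big)^{1/2}\le S^{1/2-6\theta}.
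\]
Choose $Q,Q'\in\cF$ with $|\Delta(Q,Q')|$ maximal. Then $\cF$ lies in the parallelogram $[-1,1]Q+[-1,1]Q'$, which contains $O(S^{1/2-6\theta})$ lattice points. This proves our assertion about $\cF$.

There are $O(\log S)$ values of $j$. Hence every prime with a partner is aligned with one of $O(S^{1/2-6\theta}\log S)$ primitive forms at $y_0$, each of height at most $R^{\beta+2}$. By (G2), each of these forms accounts for at most $R^{1/2+\theta}\le S^{1/2+3\theta}$ primes.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

By Dani's theorem \cite{Da}, every ergodic $U$-invariant probability measure on $X$ is either $\bm_X$ or is carried by a periodic orbit. A lattice has a periodic $U$-orbit exactly when it has a nonzero vector on the vertical axis. Letting $X_1\to0$ in Proposition~\ref{vectors}(a), we see that $\mu$ gives no mass to such lattices.

Let $F\ge0$ be continuous on $\cL$. By Theorem~\ref{Uinv}, the image of $F(b)\,d\mu$ in $X$ is $U$-invariant, so it is a multiple of $\bm_X$. This holds for every limit measure $\mu$ as in \S\ref{limits}, and the $\mu_i$ are tight. Write $x_n=a(n^\kappa)u(n\alpha_i)x_0$. We conclude that for every sequence $b_i\in\cL$ and every bounded continuous $\phi:X\to\R$ with $\int\phi\,d\bm_X=0$,
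\begin{equation}\label{weighted}
\frac1{\log(N_i/N_i')}\sum_{N_i'<n\le N_i}\frac{b_i(\log n)\,\phi(x_n)}n\longrightarrow0 .
\end{equation}

Now let $w\in C_c^1(\R_{>0})$ be real valued, and put
\[
V_i(N)=\frac1N\sum_nw\Big(\frac nN\Big)\phi(x_n),\qquad
\tilde b_i(t)=\sum_{N_i'<N\le N_i}\frac{V_i(N)}N\cdot\frac{e^t}N\,w\Big(\frac{e^t}N\Big).
\]
The functions $\tilde b_i$ and their derivatives are bounded uniformly in $i$. So, after multiplication by a fixed constant, they lie in $\cL$. Moreover,
\[
\sum_{N_i'<N\le N_i}\frac{V_i(N)^2}N=\sum_{N_i'<n\le N_i}\frac{\tilde b_i(\log n)\,\phi(x_n)}n+O(1).
\]
By \eqref{weighted}, the logarithmic mean of $|V_i(N)|$ tends to $0$.

Finally, let $\Phi\in C_c(\R_{>0}\times X)$ and put $\widetilde\Phi(t,x)=\Phi(t,a(t^{-\kappa})x)$. The two functions have the same integral against $dt\times\bm_X$, and
\[
\int\Phi\,d\bm_{N,\alpha_i}=\frac1N\sum_n\widetilde\Phi(n/N,x_n).
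\]
We approximate $\widetilde\Phi$ uniformly by finite sums of products $w(t)\phi(x)$ supported in a fixed compact set, and split each $\phi$ into its mean and a function of mean zero. The means give Riemann sums. The other terms have just been shown to be negligible. \qed

\section{Proof of Theorem~\ref{pair}}

Here $\kappa=2$. As in \cite{MS}, we express the pair correlation as a count of lattice points. The counting function is unbounded on $X$, so we first need an estimate for its tail. This estimate holds for all large $N$.

\begin{lemma}\label{ui}
Let $\alpha$ be as in Theorem~\ref{pair}, and fix $C\ge1$ and $F\ge1$. The number of triples $(m,n,k)\in\Z^3$ with
\[
1\le m,n\le CN,\qquad|mn\alpha+k|\le C/N,\qquad\gcd(mn,k)>F
\]
is $O_C(NF^{-1/10})+o(N)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Put $f=\gcd(mn,k)$ and $w=f^{-1}(mn,mn\alpha+k)$. The vector $w$ is primitive. Each pair $(f,w)$ comes from at most $\tau(f)\tau(r(w))$ triples. By Lemma~\ref{imprim}, the triples with $f>(\log N)^{D_0}$ are $o(N)$ in number.

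For the other triples write $f=f_1f_2$, $m=f_1m'$ and $n=f_2n'$, so that $r(w)=m'n'$. By the symmetry between $m$ and $n$ we may assume that $f_1\ge f_2$. If $m'\in(M,2M]$, then $w\in\cW(A,B)$, where
\[
A=2CMN/f_2,\qquad B=C/(Nf),\qquad AB/M\asymp_C(f_1f_2^2)^{-1}.
\]
By \eqref{prim}, each $m'$ occurs with $O_C(1)$ vectors $w$. So the ranges $M\le\sqrt N$ contribute $o(N)$ in total. For $M>\sqrt N$, Lemma~\ref{count}(b) shows that $O_C(M(f_1f_2^2)^{-2/5})$ values of $m'$ occur. Summing over dyadic $M\le CN/f_1$, and then over $f_1$ and $f_2$, we obtain the bound
\[
\ll_CN\sum_{f_1>\sqrt F}\ \sum_{f_2\le f_1}f_1^{-7/5}f_2^{-4/5}\ll NF^{-1/10}.\qedhere
\]
\end{proof}

Let $\cN$ be the intersection of the sets given by Corollary~\ref{density} for $\alpha$, $2\alpha$ and $4\alpha$, and let $\alpha'$ be any of these three numbers. Let $\psi$ be the indicator function of a bounded convex subset of $\R_{>0}^2\times\R$. We claim that, along $\cN$,
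\begin{equation}\label{triples}
\frac1N\sum_{n,m\ge1}\ \sum_{k\in\Z}\psi\Big(\frac nN,\frac mN,N(mn\alpha'+k)\Big)\longrightarrow\int\psi .
\end{equation}

The terms with $\gcd(m,k)\le F$ add up to $\int\Phi_F\,d\bm_{N,\alpha'}$, where
\[
\Phi_F(t,\Lambda)=\sum_{j\le F}\ \sum_{v\in\Lambda\text{ primitive}}\psi(t,jv).
\]
A unimodular lattice has boundedly many primitive vectors in a fixed bounded set, so $\Phi_F$ is bounded. It is also continuous almost everywhere, and it vanishes for large $t$. On each set $(0,C]\times X$ the total mass of $\bm_{N,\alpha'}$ tends to $C$, which is the mass of the limit measure. Hence the weak$^*$ convergence applies to $\Phi_F$. By Siegel's mean value formula the limit is
\[
\zeta(2)^{-1}\sum_{j\le F}j^{-2}\int\psi .
\]
Lemma~\ref{ui} bounds the remaining terms. Letting $F\to\infty$ proves \eqref{triples}.

To finish, put $m=j-l$ and $n=j+l$ for $1\le l<j\le N$. For $N>2s$ this gives
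\[
R_N(s,\alpha)=\frac2N\sum_{\substack{n,m\ge1\\ m\equiv n\ (2)}}\ \sum_{k\in\Z}\psi\Big(\frac nN,\frac mN,N(mn\alpha+k)\Big),
\]
where $\psi$ is the indicator function of
\[
\{(t,x,y):\ 0<x<t,\ x+t\le2,\ |y|\le s\}.
\]
This set has volume $2s$. We remove the parity condition with the identity
\[
\mathbf 1_{m\equiv n\ (2)}=1-\mathbf 1_{2\mid m}-\mathbf 1_{2\mid n}+2\cdot\mathbf 1_{2\mid m}\mathbf 1_{2\mid n}.
\]
After rescaling $\psi$, the four resulting sums are of the form \eqref{triples}, with $\alpha'=\alpha,2\alpha,2\alpha,4\alpha$. Therefore, along $\cN$,
\[
R_N(s,\alpha)\longrightarrow2\Big(1-\frac12-\frac12+\frac24\Big)\cdot2s=2s .
\]
This proves Theorem~\ref{pair}. \qed

\end{document}
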